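\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\P{\mathbb P}\def\E{\mathbb E}\def\Z{\mathbb Z}\def\R{\mathbb R}
\def\bP{\mathbf P}\def\bE{\mathbf E}\def\qP{\mathrm P}\def\qE{\mathrm E}
\def\1{\mathbf 1}\def\ii{\mathbf i}\def\cE{\mathcal E}
\newcommand{\rmd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}

\title[Exact superdiffusivity on the 3D Manhattan lattice]{Exact superdiffusivity and a quenched invariance principle for the three-dimensional randomly oriented Manhattan lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Orient every axis-parallel line of $\Z^3$ by an independent fair coin, and let a particle jump at rate one along each of the three oriented lines through its position. We prove that its mean squared displacement is asymptotic to $3\sqrt{2/\pi}\,t\sqrt{\log t}$, both on average and in almost every environment, and that in almost every environment the rescaled path converges to Brownian motion. This proves the three-dimensional conjecture of Ledger, T\'oth and Valk\'o, with the exact constant. The best earlier bounds, due to Nguyen, concerned the Laplace transform and lost powers of $\log\log t$. In dimension two, we prove a lower bound of the conjectured order $t^{4/3}$ for the second moment of the maximal displacement.
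\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An elliptic random walk with a stationary divergence-free drift obeys a central limit theorem if the drift satisfies the $\mathcal H_{-1}$ condition \cite{KT17,Toth18}. When this condition fails, one expects the walk to be superdiffusive. A basic example is the randomly oriented Manhattan lattice, proposed in the plane by Redner \cite{Red89} and studied in all dimensions by Ledger, T\'oth and Valk\'o \cite{LTV18}. This walk is diffusive for $d\ge4$ and superdiffusive for $d\in\{2,3\}$. In the critical dimension $d=3$, the correction to diffusive scaling is logarithmic.

To define the model, give each line $\ell$ of $\Z^d$ parallel to a coordinate axis an independent uniform sign $\omega_\ell\in\{-1,1\}$. Let $\P$ be the law of these signs, and let $\omega_i(x)$ be the sign of the line through $x$ parallel to the basis vector $e_i$. Given $\omega$, the walk $(X_t)_{t\ge0}$ jumps from $x$ to $x+\omega_i(x)e_i$ at rate one, for each $1\le i\le d$. We write $\qP^\omega_x$ for its quenched law from $x$, and $\bP=\E\,\qP_0^\omega$ for its annealed law. Set
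\[
D(\lambda):=\int_0^\infty e^{-\lambda t}\,\bE|X_t|^2\rmd t .
\]
It was conjectured in \cite{LTV18} that $\bE|X_t|^2\asymp t\sqrt{\log t}$ for $d=3$ and $\bE|X_t|^2\asymp t^{4/3}$ for $d=2$. For $d=3$, Nguyen \cite{Ngu26} showed that $\lambda^2D(\lambda)/\sqrt{|\log\lambda|}$ lies between constant multiples of $(\log|\log\lambda|)^{-2-\eps}$ and $(\log|\log\lambda|)^{2+\eps}$. Our first result removes these factors and identifies the limit.

\begin{theorem}\label{thm:laplace}
Let $d=3$. There is $C<\infty$ such that, for all $\lambda\in(0,e^{-3}]$,
\[
\Big|\lambda^2D(\lambda)-3\sqrt{2/\pi}\,\sqrt{|\log\lambda|}\Big|\le C|\log\lambda|^{1/4}(\log|\log\lambda|)^{C}.
\]
\end{theorem}

The second result holds in real time and in a fixed environment. Let $\mathsf B$ be a standard Brownian motion in $\R^3$, and define $\sigma_t>0$ by $\sigma_t^2=t\sqrt{(2/\pi)\log t}$.

\begin{theorem}\label{thm:ip}
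Let $d=3$. For $\P$-almost every $\omega$, the law of $(X_{st}/\sigma_t)_{s\ge0}$ under $\qP_0^\omega$ converges to the law of $\mathsf B$ in the Skorokhod space as $t\to\infty$. For every $q>0$, both $\qE_0^\omega|X_t/\sigma_t|^q$ (almost surely) and $\bE|X_t/\sigma_t|^q$ converge to the $q$-th moment of $|\mathsf B_1|$. In particular, almost surely,
\[
\lim_{t\to\infty}\frac{\qE_0^\omega|X_t|^2}{t\sqrt{\log t}}=\lim_{t\to\infty}\frac{\bE|X_t|^2}{t\sqrt{\log t}}=3\sqrt{\frac2\pi}.
\]
\end{theorem}

For $d=2$, the known bounds are $c\lambda^{-9/4}\le D(\lambda)\le C\lambda^{-5/2}$ \cite{LTV18}. They correspond to the exponents $5/4$ and $3/2$ in real time. A short separate argument reaches the conjectured exponent from below.

\begin{theorem}\label{thm:2d}
Let $d=2$. There is $c>0$ such that $\bE\sup_{s\le t}|X_s|^2\ge ct^{4/3}$ for all $t\ge1$. Moreover,
\[
\limsup_{t\to\infty}t^{-4/3}\,\bE|X_t|^2>0\quad\text{and}\quad\limsup_{\lambda\to0}\lambda^{7/3}D(\lambda)>0 .
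\]
\end{theorem}

\begin{remark}
Theorem~\ref{thm:ip} settles the conjecture for $d=3$. We do not claim that the error term in Theorem~\ref{thm:laplace} is optimal. For $d=2$ the conjecture remains open: we prove no new upper bound, and we cannot replace $\limsup$ by $\liminf$ in Theorem~\ref{thm:2d}.
\end{remark}

The closest earlier work is \cite{Ngu26}. It adapts to a Rademacher chaos the recursive resolvent estimates of Yau \cite{Yau04} and of Cannizzaro, Haunschmid-Sibitz and Toninelli \cite{CHT22}. Sharp results are known for some other critical models. For diffusion in the curl of the planar Gaussian free field, the order $t\sqrt{\log t}$ was obtained in \cite{CMOW25}. Armstrong, Bou-Rabee and Kuusi \cite{ABK24} proved a quenched invariance principle for a class of continuum drifts containing that example. Their drifts are built from fields with finite ranges of dependence, whereas ours is constant along infinite lines. Exact asymptotics and Gaussian limits were proved for the critical stochastic Burgers equation in \cite{CMT25} and for planar asymmetric exclusion in \cite{Mou26}. Bou-Rabee and Peres \cite{BP26} proved that the planar Manhattan walk is transient, by bounding the Fourier transform of the averaged resolvent. That function is also our main object.

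The paper is organized as follows. In Section~\ref{sec:res} we derive an approximate self-consistent equation for the averaged resolvent. Its error is controlled by the variance of the quenched expected time spent on one line. In Section~\ref{sec:line} we show that distant time scales contribute almost uncorrelated amounts to this time, and we solve the equation up to powers of $\log|\log\lambda|$. In Section~\ref{sec:conc} we use this preliminary solution to show that the quenched resolvent is close to its average in operator norm. This improves the variance bound enough to make the equation asymptotically exact. Theorems~\ref{thm:laplace} and~\ref{thm:ip} are proved in Section~\ref{sec:msd}, and Theorem~\ref{thm:2d} in Section~\ref{sec:2d}.

We use no chaos expansion and no estimate from \cite{Ngu26}. Combining a self-consistent equation with concentration of the resolvent is a method from random matrix theory; Black, Drogin and Hern\'andez \cite{BDH25} applied it to the Anderson model. Here the concentration comes from the maximum principle and the energy identity. We also borrow the annealed gradient estimate of Delmotte and Deuschel \cite{DD05}, the forward-backward martingales of Lyons and Zheng \cite{LZ88}, and a decomposition modeled on the multiscale Poincar\'e inequality \cite{AKM19}. The planar argument is a Cram\'er--Rao inequality, in the spirit of the variance lower bounds in \cite{WA90,BS10}.

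\section{Resolvent method}\label{sec:res}

This section contains rough estimates on the walk and the self-consistent equation. Until Section~\ref{sec:2d} we take $d=3$.

\subsection{Notation}
Constants $c,C\in(0,\infty)$ may change from line to line. For $N\ge3$ we write
\[
A\lessapprox_N A'\qquad\text{if}\qquad A\le C(\log N)^CA'.
\]
The $L^q$ norm of a random variable is $\|\cdot\|_q$. The norm of $\ell^2(\Z^3)$ and the corresponding operator norm are both written $\|\cdot\|$. The shift $\tau_z$ is given by $(\tau_z\omega)_i(x)=\omega_i(x+z)$. We set $X_t^*:=\sup_{s\le t}|X_s-X_0|$, and $\zeta_\lambda$ denotes an independent exponential time of rate $\lambda$.

The quenched generator is $G=G^\omega=S+\sum_i\omega_i\partial_i$, where
\[
Sf(x)=\frac12\sum_{|y-x|=1}(f(y)-f(x)),\qquad \partial_if(x)=\frac{f(x+e_i)-f(x-e_i)}2 .
\]
Since $\omega_i$ is constant in the direction $e_i$, the adjoint of $G^\omega$ is $G^{-\omega}$, and for real $f$,
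\[
-\langle f,Gf\rangle=\cE(f):=\frac12\sum_{x,i}(f(x+e_i)-f(x))^2 .
\]
Thus $P_t=e^{tG}$ is doubly stochastic. Under $\bP$, the environment seen from the walker is stationary and $X$ has stationary increments. The model is invariant in law under signed permutations of the coordinates and under $\omega\mapsto-\omega$.

Two consequences of the stationarity of increments hold in every dimension. Averaging $\bE|X_t|^2\le2\bE|X_s|^2+2\bE|X_{t-s}|^2$ over $s\in[0,t]$ gives
\begin{equation}\label{eq:tauber}
\bE|X_t|^2\le 4e\,t^{-1}D(1/t).
\end{equation}
Dyadic chaining gives, for every integer $m\ge0$ and every $q\ge2$,
\begin{equation}\label{eq:chain}
\|X_t^*\|_2\le\sum_{l=0}^m2^{l/2}\|X_{t2^{-l}}\|_2+2^{m/q}\|X^*_{t2^{-m}}\|_q .
\end{equation}

\subsection{A priori estimates}

\begin{lemma}\label{lem:heat}
For all $\omega$, $t>0$ and $x,y,x',y'\in\Z^3$,
\begin{gather}
\|P_t(x,\cdot)\|^2+\|P_t(\cdot,y)\|^2+P_t(x,y)\le Ct^{-3/2},\label{eq:nash}\\
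\|P_t(x,y)-P_t(x',y')\|_2\le C(|x-x'|+|y-y'|)\,t^{-2}.\label{eq:grad}
\end{gather}
\end{lemma}

\begin{proof}
The function $f_t=P_t(\cdot,y)$ has $\ell^1$ norm one. By the Nash inequality on $\Z^3$, $\frac{d}{dt}\|f_t\|^2=-2\cE(f_t)\le-c\|f_t\|^{10/3}$, so $\|f_t\|^2\le Ct^{-3/2}$. The same holds for $-\omega$, and the semigroup property gives \eqref{eq:nash}.

For $s\in[t/3,2t/3]$, write $P_t=P_sP_{t-s}$. By Cauchy--Schwarz, \eqref{eq:nash} and stationarity,
\[
\E|P_t(x+e_i,y)-P_t(x,y)|^2\le Ct^{-3/2}\,\E\|P_s(x+e_i,\cdot)-P_s(x,\cdot)\|^2\le Ct^{-3/2}\,\E\,\cE(f_s).
\]
Now average over $s$, using $2\int_{t/3}^\infty\cE(f_s)\rmd s\le\|f_{t/3}\|^2\le Ct^{-3/2}$. The second variable is treated by passing to $-\omega$.
\end{proof}

\begin{lemma}\label{lem:tail}
For $q\ge2$ and $t\ge e$, we have $\|X_t^*\|_q\le Cq^3\sqrt{t\log t}$. Consequently, with $\rho_t:=\sqrt t(\log t)^5$, for every $m\ge1$,
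\begin{equation}\label{eq:tail}
\bP(X_t^*>\rho_t)\le C_mt^{-m}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $n\ge2$ and put $\phi=(n^{-1}-S)^{-1}\omega_1$. This is a linear combination of signs whose coefficients form a massive Green function on $\Z^2$. The Khintchine inequality and the Plancherel formula give
\[
\|\phi(0)\|_q\le C\sqrt{qn},\qquad\|\phi(e_i)-\phi(0)\|_q\le C\sqrt{q\log n}.
\]
Let $(Y_k)$ be the jump chain. Seen from its endpoint, the reversed chain is the jump chain in $-\omega$. Hence
\[
\xi_k^\pm:=\phi(Y_{k\pm1})-\phi(Y_k)-\tfrac13G^{\pm\omega}\phi(Y_k)
\]
are forward and backward martingale differences, with $\|\xi_k^\pm\|_q\le C\sqrt{q\log n}$. Since $S\phi=\phi/n-\omega_1$,
\[
\frac23\sum_{k=1}^m\omega_1(Y_k)=\sum_{k=1}^m(\xi_k^++\xi_k^-)+\frac2{3n}\sum_{k=1}^m\phi(Y_k)-[\phi(Y_{m+1})-\phi(Y_m)]+[\phi(Y_1)-\phi(Y_0)].
\]
By the inequalities of Burkholder and Doob, the maximum of the right side over $m\le n$ has $L^q$ norm at most $Cq^{3/2}\sqrt{n\log n}$. Also, $Y_m\cdot e_1-\frac13\sum_{k<m}\omega_1(Y_k)$ is a martingale with bounded increments. Thus $\|\max_{m\le n}|Y_m|\|_q\le Cq^{3/2}\sqrt{n\log n}$.

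The number of jumps up to time $t$ is Poisson with mean $3t$ and is independent of $Y$. Averaging over it costs at most a factor $Cq$. Markov's inequality with $q=(m+1)\log t$ gives \eqref{eq:tail}.
\end{proof}

\subsection{The self-consistent equation}
Let $\lambda\in(0,1]$, $R_\lambda=(\lambda-G)^{-1}$ and $\chi_p(x)=e^{\ii p\cdot x}$. For $p\in[-\pi,\pi]^3$ and $k\in[-\pi,\pi]$, define
\begin{gather*}
g_\lambda(p):=\E R_\lambda\chi_p(0),\qquad H_\lambda(k):=\sum_{n\in\Z}R_\lambda(0,ne_1)e^{\ii kn},\\
h_\lambda(k):=\E H_\lambda(k),\qquad V_\lambda(k):=\E|H_\lambda(k)-h_\lambda(k)|^2 .
\end{gather*}
The functions $g_\lambda$ and $h_\lambda$ are real and even by symmetry, and
\begin{equation}\label{eq:hg}
h_\lambda(k)=\frac1{4\pi^2}\int_{[-\pi,\pi]^2}g_\lambda(k,q)\rmd q .
\end{equation}
Put $\theta(p)=\sum_i(1-\cos p_i)$, $\kappa_\lambda=\lambda^2D(\lambda)/6$, and
\[
\Sigma_\lambda(p):=\lambda+\theta(p)+\sum_ih_\lambda(p_i)\sin^2p_i,\qquad
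\delta_\lambda(p)^2:=\frac2{\Sigma_\lambda(p)}\sum_iV_\lambda(p_i)\sin^2p_i .
\]

\begin{proposition}\label{prop:dyson}
We have $0<g_\lambda\le(\lambda+\theta)^{-1}$, so $h_\lambda>0$. Moreover,
\begin{gather}
(1+\delta_\lambda)^{-2}\le g_\lambda\Sigma_\lambda\le(1+\delta_\lambda)^2,\label{eq:dyson}\\
\big|\kappa_\lambda-\tfrac12-h_\lambda(0)\big|\le\sqrt{2\kappa_\lambda V_\lambda(0)}.\label{eq:dyson0}
\end{gather}
\end{proposition}

\begin{proof}
We drop the index $\lambda$ and write $g=g(p)$. The function $u=R\chi_p$ satisfies $u^\omega(x+z)=\chi_p(z)u^{\tau_z\omega}(x)$. Multiply $(\lambda-G)u(0)=1$ by $\overline{u(0)}$, then take expectations and real parts. The drift term vanishes because $\omega_i$ is invariant under $\tau_{e_i}$. We obtain
\[
\lambda\,\E|u(0)|^2+\frac12\sum_i\E|u(e_i)-u(0)|^2=g .
\]
Hence $g>0$. Jensen's inequality gives $(\lambda+\theta)g^2\le g$ and
\begin{equation}\label{eq:energy}
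\sum_i\|\partial_iu(0)\|_2^2\le2g(1-\lambda g).
\end{equation}
Taking expectations in the equation itself gives
\begin{equation}\label{eq:mean}
(\lambda+\theta(p))g-\sum_i\ii\sin p_i\,\E[\omega_i(0)u(0)]=1 .
\end{equation}

Let $\ell$ be the $i$-th coordinate axis. A superscript $\ell$ indicates that the sign $\omega_\ell$ has been flipped. The resolvent identity reads $u-u^\ell=2\omega_\ell R^\ell(\1_\ell\,\partial_iu)$. Translations along $\ell$ commute with the flip, so
\[
\E[\omega_\ell u(0)]=\tfrac12\E[\omega_\ell(u-u^\ell)(0)]=\E\sum_{x\in\ell}R^\ell(0,x)\partial_iu(x)=\E[\widetilde H\,\partial_iu(0)],
\]
where $\widetilde H=\sum_{x\in\ell}R^\ell(-x,0)\chi_p(x)$. Now $R^\ell(-x,0)$ is the value of $R(0,-x)$ in the environment $-\omega^\ell$. Therefore $\widetilde H$ has the law of $\overline{H(p_i)}$. Since $\E\,\partial_iu(0)=\ii g\sin p_i$, we get
\[
\big|\E[\omega_i(0)u(0)]-\ii g\,h(p_i)\sin p_i\big|\le V(p_i)^{1/2}\|\partial_iu(0)\|_2 .
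\]
Together with \eqref{eq:energy} and \eqref{eq:mean}, this yields
\begin{equation}\label{eq:dysonraw}
|g\Sigma-1|^2\le2g(1-\lambda g)\sum_iV(p_i)\sin^2p_i .
\end{equation}
So $y=g\Sigma$ satisfies $|\sqrt y-1/\sqrt y|\le\delta$, which implies \eqref{eq:dyson}.

Finally, take $p=(k,0,0)$ and let $k\to0$. Then $1-\lambda g=k^2\kappa_\lambda/\lambda+o(k^2)$, and
\[
g\Sigma-1=\frac{k^2}\lambda\big(\tfrac12+h(0)-\kappa_\lambda\big)+o(k^2).
\]
As $V$ is continuous, \eqref{eq:dysonraw} gives \eqref{eq:dyson0}.
\end{proof}

\section{Time spent on a line}\label{sec:line}

We now estimate $h_\lambda$ and $V_\lambda$ by splitting time into geometric blocks. For integers $j\ge1$, real $J\ge3$ and $v>0$, set
\begin{gather*}
W_j:=\int_{e^j}^{e^{j+1}}\qP_0^\omega(X_t\in\Z e_1)\rmd t,\qquad a(J):=1+\int_0^{e^J}\bP(X_t\in\Z e_1)\rmd t,\\
J(v):=\max\{3,\log(1/v)\}.
\end{gather*}
The function $a$ is continuous and non-decreasing. From now on, for $\lambda\le e^{-3}$, we write
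\[
N:=\log(1/\lambda),\qquad L_\lambda:=\lambda^{-1/2}N^{1/4}.
\]

\subsection{Decorrelation of time scales}

\begin{lemma}\label{lem:blocks}
Let $J=J(\lambda+k^2)$ and $w=20\log J$. Then
\[
|h_\lambda(k)-a(J)|\le C+2\sum_{|j-J|\le w}\E W_j,\qquad
V_\lambda(k)\le C\log J\,\Big(1+\sum_{j\le J+w}\E W_j^2\Big).
\]
\end{lemma}

\begin{proof}
Let $Z_j=\int_{e^j}^{e^{j+1}}e^{-\lambda t}\sum_nP_t(0,ne_1)e^{\ii kn}\rmd t$. Then $|Z_j|\le W_j$ and $|H_\lambda(k)-\sum_{j\ge1}Z_j|\le e$. By \eqref{eq:tail}, the terms with $|n|>\rho_t$ contribute $O(t^{-10})$ in $L^2(\P)$ to the inner sum. There are at most $Cj^5e^{j/2}$ other terms. Applying Lemma~\ref{lem:heat} to these gives
\begin{align}
\|W_j\|_2&\le Cj^5,\qquad \|Z_j\circ\tau_z-Z_j\|_2\le Cj^5|z|e^{-j/2},\label{eq:Z1}\\
\|Z_j-W_j\|_2&\le Cj^{10}(\lambda e^j+|k|e^{j/2})+Ce^{-j},\label{eq:Z2}\\
\|Z_j\|_2&\le Cj^5\min\{\exp(-\lambda e^j),\,|k|^{-1}e^{-j/2}\}\le Cj^5e^{-(j-J)/2}.\label{eq:Z3}
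\end{align}
In \eqref{eq:Z3} we summed by parts in $n$ and used \eqref{eq:grad}. It follows that
\[
\sum_{j<J-w}\|Z_j-W_j\|_2+\sum_{j>J+w}\|Z_j\|_2\le C,
\]
which proves the first claim.

For the second, we show that
\begin{equation}\label{eq:cov}
|\Cov(Z_j,Z_l)|\le Cl^{15}e^{-(l-j)/12}\qquad\text{for }j<l .
\end{equation}
Let $s=e^{1+(j+l)/2}$ and $r=\lceil\rho_s\rceil$. Define $\widehat Z_j$ like $Z_j$, but for the walk killed on leaving $[-r,r]^3$. By \eqref{eq:tail}, $\|Z_j-\widehat Z_j\|_2\le Ce^{-l}$. Put $z_m=3rm(1,1,1)$ for $1\le m\le M$. No line meets two of the boxes $z_m+[-r,r]^3$, so the variables $\widehat Z_j\circ\tau_{z_m}$ are independent. Hence $\bar Z=M^{-1}\sum_mZ_j\circ\tau_{z_m}$ has standard deviation at most $Cl^5M^{-1/2}+Ce^{-l}$. By stationarity and \eqref{eq:Z1},
\[
|\Cov(Z_j,Z_l)-\Cov(\bar Z,Z_l)|\le\|Z_j\|_2\max_m\|Z_l\circ\tau_{z_m}-Z_l\|_2\le Cl^{15}Me^{-(l-j)/4}.
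\]
The choice $M=\lceil e^{(l-j)/6}\rceil$ gives \eqref{eq:cov}.

Now expand the variance of $\sum_{j\le J+w}Z_j$. By \eqref{eq:cov}, the pairs with $|l-j|>200\log J$ contribute $O(1)$. For the other pairs, use $|\Cov(Z_j,Z_l)|\le\E W_j^2+\E W_l^2$.
\end{proof}

\subsection{A bound from the Dirichlet form}

\begin{lemma}\label{lem:FK}
For $j\ge3$, we have $\E W_j\le C(\log j)^2$ and $\E W_j^2\le C(\log j)^2\,\E W_j+Cj^{-10}$.
\end{lemma}

\begin{proof}
We may assume that $j$ is large. Put $t=e^j$, $r=\lfloor\sqrt t/j^{10}\rfloor$ and $\mathcal T=\Z\times[-r,r]^2$. Let $\mathcal O=\int_t^{et}\1_{\mathcal T}(X_s)\rmd s$. Comparing each line of $\mathcal T$ with the axis by \eqref{eq:grad} and \eqref{eq:tail}, we get
\begin{equation}\label{eq:tube}
\big\|W_j-(2r+1)^{-2}\qE_0^\omega\mathcal O\big\|_2\le Cj^{-5}.
\end{equation}

The symmetric kernel $\1_{\mathcal T}(t^{-1}-S)^{-1}\1_{\mathcal T}$ has row sums at most
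\[
\int_0^\infty e^{-s/t}\min\{1,Cr^2/s\}\rmd s\le Cr^2\log j=:\beta^{-1}.
\]
Therefore $\beta\1_{\mathcal T}\le t^{-1}-S$ as quadratic forms, and $\|e^{s(G+\beta\1_{\mathcal T})}\|\le e^{s/t}$. Let $B=\{x:|x|\le\rho_{et}\}$. The Feynman--Kac formula and \eqref{eq:nash} give
\[
\qE_0^\omega\big[e^{\beta\mathcal O};X_{et}\in B\big]\le C\|P_t(0,\cdot)\|\,|B|^{1/2}\le Cj^8 .
\]
Since $x\le y+e^{x-y}$, taking $y=8\log j$ shows that $\beta\,\qE_0^\omega[\mathcal O;X_{et}\in B]\le C\log j$. On the event $X_{et}\notin B$ we use $\mathcal O\le et$ and \eqref{eq:tail}. With \eqref{eq:tube}, this gives $W_j\le C(\log j)^2+Z$, where $\|Z\|_2\le Cj^{-5}$. Both claims follow, the second after multiplying by $W_j$ and using $2ZW_j\le Z^2+W_j^2$.
\end{proof}

\subsection{Preliminary solution of the equation}

\begin{proposition}\label{prop:prelim}
Let $\lambda\le e^{-3}$. Then $h_\lambda(k)+\frac12\asymp a(J(\lambda+k^2))$, and
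\begin{gather}
\sqrt N\lessapprox_Na(N)\lessapprox_N\sqrt N,\qquad \kappa_\lambda\lessapprox_N\sqrt N,\label{eq:arough}\\
\lambda g_\lambda(p)\lessapprox_N\frac1{1+L_\lambda^2|p|^2}+\frac{\lambda}{|p|^2}\1_{\{|p|>\lambda^{1/4}\}},\label{eq:grough}\\
\bE(X^*_{\zeta_\lambda})^2\lessapprox_NL_\lambda^2 .\label{eq:exit}
\end{gather}
\end{proposition}

\begin{proof}
For $J=J(\lambda+k^2)\le N$, Lemmas~\ref{lem:blocks} and~\ref{lem:FK} give
\begin{equation}\label{eq:first}
|h_\lambda(k)-a(J)|\le C(\log J)^3,\qquad V_\lambda(k)\lessapprox_Ja(J).
\end{equation}
By \eqref{eq:dyson}, $1/g_\lambda(p)\le2\Sigma_\lambda(1+\delta_\lambda^2)\lessapprox_N\lambda+a(N)|p|^2$. Inserting this in \eqref{eq:hg} gives
\[
N/a(N)\lessapprox_Nh_\lambda(0)\lessapprox_Na(N).
\]
This is the lower bound on $a(N)$, for every $N\ge3$. With \eqref{eq:first} and $h_\lambda>0$, it implies $h_\lambda(k)+\frac12\asymp a(J)$.

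Since $1-\cos k\ge\frac12\sin^2k$, we have
\begin{equation}\label{eq:delta}
\delta_\lambda(p)^2\le2\max_i\frac{V_\lambda(p_i)}{h_\lambda(p_i)+1/2},
\end{equation}
and hence $\delta_\lambda\lessapprox_N1$. Also $1-\cos k+h_\lambda(k)\sin^2k\ge c\,a(J(\lambda+k^2))k^2$; for $|k|>1$ this holds because $J=3$. So \eqref{eq:dyson} and the lower bound on $a$ give
\[
g_\lambda(p)\lessapprox_N\big(\lambda+J(\lambda+|p|^2)^{1/2}|p|^2\big)^{-1}.
\]
This implies \eqref{eq:grough}. By \eqref{eq:hg} it also implies $h_\lambda(0)\lessapprox_N1+\int_3^Nu^{-1/2}\rmd u$, which is the upper bound on $a(N)$. Next, \eqref{eq:dyson0} gives $\kappa_\lambda\le1+2h_\lambda(0)+2V_\lambda(0)\lessapprox_N\sqrt N$.

By \eqref{eq:tauber}, $\bE|X_t|^2\lessapprox_{\log t}t\sqrt{\log t}$. Apply \eqref{eq:chain} with $q=4$ and $2^m\asymp(\log t)^2$. By Lemma~\ref{lem:tail}, its last term is $O(\sqrt t)$. Thus $\bE(X_t^*)^2\lessapprox_{\log t}t\sqrt{\log t}$, and \eqref{eq:exit} follows by integrating in $t$.
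\end{proof}

\section{Concentration of the resolvent}\label{sec:conc}

Proposition~\ref{prop:prelim} shows that the relevant length $L_\lambda$ is much larger than the diffusive length $\lambda^{-1/2}$. This gap makes the resolvent concentrate. Let $T_\lambda=\lambda R_\lambda$ be the transition kernel of the walk at time $\zeta_\lambda$. Its average $\bar T_\lambda=\E T_\lambda$ is a convolution with Fourier multiplier $\lambda g_\lambda\in(0,1]$. By \eqref{eq:nash}, \eqref{eq:grough} and the Plancherel formula,
\begin{equation}\label{eq:rows}
\|T_\lambda(x,\cdot)\|+\|T_\lambda(\cdot,x)\|\le C\lambda^{3/4},\qquad\|\bar T_\lambda(x,\cdot)\|\lessapprox_NL_\lambda^{-3/2}.
\end{equation}
Throughout the section, $\lambda$ is small and $\eps=1/50$. We write $B_\lambda(A)=\{x:|x|\le\lambda^{-1/2}N^A\}$.

\subsection{Transitions between cubes}
An $s$-cube is a set $sz+\{0,\dots,s-1\}^3$ with $z\in\Z^3$. Let $\Pi_s$ be the operator that averages over each $s$-cube. We use the following inequality \cite[Theorem~5.3]{BLM13}. If $F$ is a function of finitely many independent uniform signs and $\sum_\ell(F-F^\ell)^2\le v$ everywhere, then
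\begin{equation}\label{eq:BLM}
\P(|F-\E F|>y)\le2e^{-cy^2/v}\qquad\text{for }y>0 .
\end{equation}

\begin{lemma}\label{lem:cubes}
Suppose that $\lambda\le\mu\le\lambda N^2$ and $\frac12\le\mu s^2N^{2\eps-1/2}\le2$. For each $s$-cube $Q$, with probability at least $1-C\exp(-cN^{1/10})$,
\[
s^{-3}\sum_{Q'}\big|\langle\1_Q,(T_\mu-\bar T_\mu)\1_{Q'}\rangle\big|\lessapprox_NN^{-2\eps},
\]
where the sum runs over all $s$-cubes.
\end{lemma}

\begin{proof}
Let $m=\lceil N^{2\eps}\rceil$, and let $U$ be the cube of side $(2m+1)s$ concentric with $Q$. Let $R_U$ be the resolvent at $\mu$ of the walk killed on leaving $U$. For $Q'\subset U$, set
\[
F_{Q'}=s^{-3}\mu\langle\1_Q,f\rangle,\qquad f=R_U\1_{Q'},
\]
with $f=0$ outside $U$. The identity $\mu\|f\|^2+\cE(f)=\langle f,\1_{Q'}\rangle$ implies $\cE(f)\le s^3/(4\mu)$. For a line $\ell$ parallel to $e_i$,
\[
F_{Q'}-F_{Q'}^\ell=2\omega_\ell s^{-3}\big\langle\mu(R_U^\ell)^*\1_Q,\ \1_\ell\,\partial_if\big\rangle .
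\]
The maximum principle gives $0\le\mu(R_U^\ell)^*\1_Q\le\1_U$. By Cauchy--Schwarz along each line,
\[
\sum_\ell(F_{Q'}-F_{Q'}^\ell)^2\le Cs^{-6}\cdot ms\cdot\cE(f)\le\frac{Cm}{\mu s^2}\le CN^{4\eps-1/2}.
\]
Apply \eqref{eq:BLM} with $y=N^{-8\eps}$, noting that $\frac12-20\eps=\frac1{10}$. With the stated probability,
\[
\sum_{Q'\subset U}|F_{Q'}-\E F_{Q'}|\le Cm^3N^{-8\eps}\le CN^{-2\eps}.
\]

It remains to remove the killing. The killed kernel lies below $T_\mu$, and the missing mass is $1-\sum_{Q'}F_{Q'}$. So the sum in the statement is at most
\[
2\sum_{Q'\subset U}|F_{Q'}-\E F_{Q'}|+2\Big(1-\sum_{Q'\subset U}\E F_{Q'}\Big).
\]
By \eqref{eq:exit}, the last bracket is at most $\bP(X^*_{\zeta_\mu}\ge ms)\lessapprox_NL_\mu^2/(ms)^2\le CN^{-2\eps}$.
\end{proof}

\subsection{An operator norm estimate}

\begin{proposition}\label{prop:norm}
There is an event $\mathcal A_\lambda$, with $\P(\mathcal A_\lambda^c)\le\exp(-N^{1/11})$, on which the following hold for $B=B_\lambda(30)$:
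\begin{gather}
\|\1_B(T_\lambda-\bar T_\lambda)\1_B\|\le N^{-1/60},\label{eq:norm}\\
\qP_x^{\pm\omega}\big(X^*_{\zeta_\lambda}>\lambda^{-1/2}N^7\big)\le\lambda^{10}\qquad\text{for all }x\in B.\label{eq:local}
\end{gather}
\end{proposition}

\begin{proof}
Use \eqref{eq:tail} at time $N^2/\lambda$. It shows that the expectation of the left side of \eqref{eq:local} is smaller than any power of $\lambda$. By Markov's inequality and a union bound, \eqref{eq:local} fails with probability at most $\lambda$.

For \eqref{eq:norm}, we need three deterministic facts. First, the energy identity for $R_\mu f$ gives
\begin{equation}\label{eq:fact1}
\|T_\mu f\|^2+\mu^{-1}\cE(T_\mu f)=\langle f,T_\mu f\rangle .
\end{equation}
Second, for $\mu\ge\lambda$ the resolvent identity reads $T_\lambda=\frac\lambda\mu T_\mu+(1-\frac\lambda\mu)T_\lambda T_\mu$. Hence
\begin{equation}\label{eq:fact2}
\|T_\lambda f\|\le\|T_\mu f\| .
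\end{equation}
Third, suppose that $\Pi_sf=0$. The Poincar\'e inequality on cubes gives $|\langle f,u\rangle|\le Cs\|f\|\,\cE(u)^{1/2}$ for all $u$, that is, $\langle f,(-S)^{-1}f\rangle\le Cs^2\|f\|^2$. By \eqref{eq:fact1} and \eqref{eq:grough}, for $\lambda\le\mu\le\lambda N^2$,
\begin{equation}\label{eq:fact3}
\|T_\lambda f\|^2\le C\lambda s^2\|f\|^2,\qquad\langle f,\bar T_\mu f\rangle\lessapprox_N\big(s^2L_\mu^{-2}+\mu^{1/2}\big)\|f\|^2 .
\end{equation}

Choose powers of two $s_0<s_1$ with $1\le\lambda s_0^2N\le4$ and $\frac12\le\lambda s_1^2N^{2\eps-1/2}\le2$. For each power of two $s\in[s_0,s_1]$, put $\mu(s)=\lambda s_1^2/s^2$. Let $B'$ be the union of the $s_1$-cubes that meet $B$. Apply Lemma~\ref{lem:cubes}, for $\omega$ and for $-\omega$, to every such pair $(s,\mu(s))$ and every $s$-cube in $B'$. These are at most $N^C$ events. Let $\mathcal A_\lambda$ be their intersection with \eqref{eq:local}. On $\mathcal A_\lambda$, the Schur test gives
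\begin{equation}\label{eq:schur}
\|\1_{B'}\Pi_s(T_{\mu(s)}-\bar T_{\mu(s)})\Pi_s\1_{B'}\|\lessapprox_NN^{-2\eps}.
\end{equation}

Let $f$ be supported in $B'$, with $\|f\|\le1$. Write
\[
(I-\Pi_{s_1})f=(I-\Pi_{s_0})f+\sum_{s_0\le s<s_1}f_s,\qquad f_s=(\Pi_s-\Pi_{2s})f ,
\]
where the sum has $O(\log N)$ terms. By \eqref{eq:fact3}, $\|T_\lambda(I-\Pi_{s_0})f\|^2\le C/N$. Each $f_s$ is constant on $s$-cubes and satisfies $\Pi_{2s}f_s=0$. So \eqref{eq:fact1}--\eqref{eq:schur} give
\[
\|T_\lambda f_s\|^2\le\langle f_s,T_{\mu(s)}f_s\rangle\lessapprox_NN^{-2\eps}.
\]
Therefore $\|T_\lambda(I-\Pi_{s_1})\1_{B'}\|\lessapprox_NN^{-\eps}$. The same argument applies to $T_\lambda^*$. The bound also holds for $\bar T_\lambda$, by \eqref{eq:fact3} and $0\le\bar T_\lambda\le I$. Combining these three bounds with \eqref{eq:schur} for $s=s_1$, we get $\|\1_{B'}(T_\lambda-\bar T_\lambda)\1_{B'}\|\lessapprox_NN^{-1/50}$. This implies \eqref{eq:norm} for small $\lambda$.
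\end{proof}

\subsection{An improved bound for the time spent on a line}

\begin{proposition}\label{prop:W}
For $j\ge3$, we have $\E W_j^2\lessapprox_j1/j$. Consequently, with $J=J(\lambda+k^2)$,
\begin{equation}\label{eq:second}
|h_\lambda(k)-a(J)|\le C,\qquad V_\lambda(k)\lessapprox_J1 .
\end{equation}
Also, $a(J')-a(J)\le C(1+J'-J)$ for all $J'\ge J\ge3$.
\end{proposition}

\begin{proof}
The last claims follow from the first by Lemma~\ref{lem:blocks}. For the first, let $j$ be large and $\lambda=e^{-j}$, so that $N=j$. Write $T=T_\lambda$, $L=L_\lambda$ and $K=T^{60}$.

We begin by bounding $\mathcal M:=\sup_yK(0,y)$. By \eqref{eq:rows}, $\mathcal M\le C\lambda^{3/2}$ for every $\omega$. Now let $\omega\in\mathcal A_\lambda$ and $x\in B_\lambda(10)$, and put $\nu_n=T^n(x,\cdot)$. For $n\le60$, \eqref{eq:local} shows that $\nu_n$ has mass $O(\lambda^{10})$ outside $B_\lambda(30)$. Young's inequality and \eqref{eq:norm} then give
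\[
\|\nu_{n+1}\|\le\|\bar T_\lambda(0,\cdot)\|+N^{-1/60}\|\nu_n\|+C\lambda^{10}.
\]
We have $\|\nu_1\|\le C\lambda^{3/4}=CN^{3/8}L^{-3/2}$ and $29/60>3/8$. Hence $\|\nu_{30}\|\lessapprox_NL^{-3/2}$. The same holds for $T^*$. By Cauchy--Schwarz, $K(0,y)\lessapprox_NL^{-3}$ for $y\in B_\lambda(10)$. For other $y$, \eqref{eq:local} gives $K(0,y)\le C\lambda^{10}$. Thus
\begin{equation}\label{eq:M}
\mathcal M\lessapprox_NL^{-3}\qquad\text{on }\mathcal A_\lambda .
\end{equation}

The kernel $K^2$ is a mixture of the $P_t$ with a Gamma density, which is at least $c\lambda$ on $[1/\lambda,e/\lambda]$. So $W_j\le C\lambda^{-1}KF(0)$, where $F=K\1_{\Z e_1}$. Let $F^*=K^*\1_{\Z e_1}$, which has the same law as $F$. Below, $y$ ranges over $\{0\}\times\Z^2$. Jensen's inequality, stationarity in the direction $e_1$ and H\"older's inequality give
\[
\E(KF(0))^2\le\sum_z\E[K(0,z)F(z)^2]=\sum_y\E[F^*(y)F(y)^2]\le\sum_y\E F(y)^3=\E\sum_y\varphi(y)^3,
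\]
where $\varphi(y)=\sum_nK(0,y+ne_1)$.

Let $\psi(y)=\sum_nn^2K(0,y+ne_1)$. For every $b\ge1$ we have $\varphi\le3b\mathcal M+b^{-2}\psi$. If $\varphi\ge6\mathcal M$, choose $b=\varphi/(6\mathcal M)$ to get $\varphi^3\le72\mathcal M^2\psi$. Otherwise $\varphi^3\le36\mathcal M^2\varphi$. Hence
\[
\E W_j^2\le C\lambda^{-2}\,\E[\mathcal M^2\Xi],\qquad\Xi:=\sum_z(1+|z|^2)K(0,z).
\]
Stationarity of the increments and \eqref{eq:exit} give $\E\Xi\lessapprox_NL^2$. Lemma~\ref{lem:tail} gives $\|\Xi\|_2\le CN/\lambda$. Splitting according to $\mathcal A_\lambda$ and using \eqref{eq:M}, we conclude that
\[
\E W_j^2\lessapprox_N\lambda^{-2}L^{-4}+N\,\P(\mathcal A_\lambda^c)^{1/2}\le C/N .\qedhere
\]
\end{proof}

\section{Asymptotics of the mean squared displacement}\label{sec:msd}

With \eqref{eq:second}, the self-consistent equation becomes asymptotically exact. We first solve it. We then transfer the solution to a fixed environment, uniformly in the starting point.

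\subsection{Proof of Theorem~\ref{thm:laplace}}

\begin{proposition}\label{prop:sharp}
Let $\lambda\le e^{-3}$, $p\in[-\pi,\pi]^3$ and $J=J(\lambda+|p|^2)$. Then
\begin{gather}
\big|g_\lambda(p)(\lambda+a(J)|p|^2)-1\big|\lessapprox_JJ^{-1/4},\label{eq:gsharp}\\
\big|a(N)-\sqrt{N/(2\pi)}\big|\lessapprox_NN^{1/4}.\label{eq:asharp}
\end{gather}
\end{proposition}

\begin{proof}
Let $J_i=J(\lambda+p_i^2)\ge J$. By \eqref{eq:delta}, \eqref{eq:second} and Proposition~\ref{prop:prelim}, $\delta_\lambda(p)\lessapprox_JJ^{-1/4}$. Since $J_i-J\le\log(|p|^2/p_i^2)$, Proposition~\ref{prop:W} gives
\[
|h_\lambda(p_i)-a(J)|\,p_i^2\le C|p|^2 .
\]
Moreover, $a(J)(p_i^2-\sin^2p_i)\le CJ|p|^4\le C|p|^2$. Thus $\Sigma_\lambda(p)=\lambda+(a(J)+O(1))|p|^2$. For large $J$, \eqref{eq:gsharp} now follows from \eqref{eq:dyson} and \eqref{eq:arough}. For bounded $J$, it follows from $g_\lambda\le(\lambda+\theta)^{-1}$.

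Insert \eqref{eq:gsharp} in \eqref{eq:hg} with $k=0$. The regions $|q|^2\le\lambda$ and $|q|^2\ge e^{-3}$ contribute $O(1)$. In the remaining region, put $|q|^2=e^{-u}$. There $a(J)=a(u)+O(1)$, so
\[
\big|a(u)|q|^2g_\lambda(0,q)-1\big|\lessapprox_uu^{-1/4}.
\]
The area element is $\pi|q|^2\rmd u$. By \eqref{eq:second} and \eqref{eq:arough}, we obtain
\[
|a(N)-b(N)|\lessapprox_NN^{1/4},\qquad\text{where }b(N):=\frac1{4\pi}\int_3^N\frac{\rmd u}{a(u)} .
\]
Since $(b^2)'=b/(2\pi a)$, it follows that $|(b^2)'(N)-1/(2\pi)|\lessapprox_NN^{-1/4}$. Integrating in $N$ proves \eqref{eq:asharp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:laplace}]
By \eqref{eq:dyson0}, \eqref{eq:arough} and \eqref{eq:second}, $|\kappa_\lambda-a(N)|\lessapprox_NN^{1/4}$. The theorem follows from \eqref{eq:asharp}, since $\lambda^2D(\lambda)=6\kappa_\lambda$ and $6/\sqrt{2\pi}=3\sqrt{2/\pi}$.
\end{proof}

\subsection{Uniform approximation of the resolvent}
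Let $t$ be large, $\lambda=1/t$ and $\eta=1/300$. Put $\mu_k=\lambda N^{20}e^{-k}$ for $0\le k\le m$, where $m$ is the last index with $\mu_m\ge\lambda N^\eta$. Put $\mu_{m+1}=\lambda$. Then $m=O(\log N)$, and the event $\mathcal G_t:=\bigcap_{k=0}^{m+1}\mathcal A_{\mu_k}$ satisfies
\begin{equation}\label{eq:good}
\P(\mathcal G_t^c)\le\exp(-N^{1/12}).
\end{equation}

\begin{lemma}\label{lem:uniform}
Fix $\xi\in\R^3$ and let $p=\xi/\sigma_t$. Then
\[
\lim_{t\to\infty}\ \sup_{\omega\in\mathcal G_t}\ \sup_{x\in B_\lambda(10)}\Big|T_\lambda\chi_p(x)-\frac{\chi_p(x)}{1+|\xi|^2/2}\Big|=0 .
\]
\end{lemma}

\begin{proof}
Write $T_k,\bar T_k,L_k$ for the objects at $\mu_k$, and let $\Delta_k=T_k-\bar T_k$. Kernels act on measures from the right. Let $B=B_\lambda(11)$, which is contained in each $B_{\mu_k}(30)$. On $\mathcal G_t$ we have $\|\1_B\Delta_k\1_B\|\le2N^{-1/60}$.

By \eqref{eq:local} and \eqref{eq:tail}, a step of $T_k$ or $\bar T_k$ from a point of $B$ is longer than $\mu_k^{-1/2}N^7$ with probability at most $\lambda^9$. So a sequence of $O(\log N)$ such steps from $x\in B_\lambda(10)$ stays in the ball $\frac12B$ of half the radius, except with probability $\lambda^8$. We may therefore insert $\1_B$ between the factors of the products below, at a cost $O(\lambda^8)$ in $\ell^1$.

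We first show that, for $z\in\frac12B$ and $1\le k\le m+1$, the measure $\nu=\bar T_{k-1}(z,\cdot)$ satisfies
\begin{equation}\label{eq:TV1}
\|\nu\Delta_k\|_{\ell^1}\le N^{-\eta}.
\end{equation}
Let $Z$ be the ball of radius $N^\eta L_k$ around $z$. Both $\nu T_k$ and $\nu\bar T_k$ are probability measures, so
\[
\|\nu\Delta_k\|_{\ell^1}\le2|Z|^{1/2}\|\1_Z\cdot(\nu\Delta_k)\|+2\,\nu\bar T_k(Z^c).
\]
We have $L_{k-1}\le L_k\le CN^{\eta/2}L_{k-1}$. By \eqref{eq:rows} and \eqref{eq:exit}, the right side is $\lessapprox_NN^{9\eta/4-1/60}+N^{-2\eta}$. This proves \eqref{eq:TV1}.

Now fix $x\in B_\lambda(10)$, let $\nu_k=(T_0\cdots T_k)(x,\cdot)$, and set $n=2000$. For $n\le k\le m+1$, substituting $T_i=\bar T_i+\Delta_i$ repeatedly gives
\[
\nu_{k-1}\Delta_k=\sum_{i=k-n+2}^k\nu_{i-2}\bar T_{i-1}\Delta_i\cdots\Delta_k+\nu_{k-n}\Delta_{k-n+1}\cdots\Delta_k .
\]
Each $\Delta_i$ at most doubles the $\ell^1$ norm. So, by \eqref{eq:TV1}, the sum has $\ell^1$ norm $O(N^{-\eta})$. By \eqref{eq:rows}, the last term has $\ell^1$ norm at most
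\[
C|B|^{1/2}\mu_0^{3/4}N^{-n/60}+C\lambda^8\le CN^{32-n/60}\le C/N .
\]
Telescoping over $k$, we obtain
\begin{equation}\label{eq:TV2}
\|\nu_{m+1}-\nu_{n-1}\bar T_n\cdots\bar T_{m+1}\|_{\ell^1}\le CN^{-\eta}\log N .
\end{equation}

We integrate $\chi_p$ against both measures. The function $u=T_\lambda\chi_p$ satisfies $|Gu|\le2\lambda$. Hence $|T_ku-u|=|R_{\mu_k}Gu|\le2\lambda/\mu_k$. Since $\sum_{k\le m}\lambda/\mu_k\le CN^{-\eta}$, the first measure gives $u(x)+o(1)$. The second gives
\[
\nu_{n-1}(\chi_p)\prod_{k=n}^{m+1}\mu_kg_{\mu_k}(p).
\]
Up to negligible mass, $\nu_{n-1}$ lives within distance $C\lambda^{-1/2}N^{-3}$ of $x$. So $\nu_{n-1}(\chi_p)=\chi_p(x)+o(1)$. By \eqref{eq:exit}, $0\le1-\mu_kg_{\mu_k}(p)\lessapprox_N|\xi|^2\lambda/\mu_k$, so the product over $k\le m$ tends to one. Finally, $\lambda g_\lambda(p)\to(1+|\xi|^2/2)^{-1}$ by Proposition~\ref{prop:sharp} and the definition of $\sigma_t$. The lemma follows from \eqref{eq:TV2}.
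\end{proof}

\subsection{Proof of Theorem~\ref{thm:ip}}
Until the last paragraph, all limits are as $t\to\infty$ and are uniform over $\omega\in\mathcal G_t$. Fix $s_0>0$ and $\xi\in\R^3$. Let $p=\xi/\sigma_t$ and $u=T_\lambda\chi_p$. Since $Gu=\lambda(u-\chi_p)$,
\[
\qE_x^\omega u(X_{st})-u(x)=\int_0^s\qE_x^\omega(u-\chi_p)(X_{s't})\rmd s'.
\]
By \eqref{eq:local}, the walk from $x\in B_\lambda(9)$ stays in $B_\lambda(10)$ up to time $s_0t$, except with probability $e^{s_0}\lambda^{10}$. Lemma~\ref{lem:uniform} therefore shows that $v(s)=\qE_x^\omega\chi_p(X_{st}-x)$ satisfies
\[
v(s)=1-\frac{|\xi|^2}2\int_0^sv(s')\rmd s'+o(1).
\]
By Gronwall's lemma, $v(s)\to e^{-s|\xi|^2/2}$, uniformly in $s\le s_0$ and $x\in B_\lambda(9)$. The Markov property then gives convergence of the finite-dimensional distributions under $\qP_0^\omega$.

For $x\in B_\lambda(8)$ and fixed $s,y>0$, the strong Markov property gives
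\[
\qP_x^\omega(X^*_{st}>2y\sigma_t)\le2\sup_{z\in B_\lambda(9)}\sup_{s'\le s}\qP_z^\omega(|X_{s't}-z|\ge y\sigma_t)\le2\Pr(|\mathsf B_s|\ge y)+o(1).
\]
The bound is uniform in $x$, and the walk from $0$ stays in $B_\lambda(8)$ up to time $s_0t$ with probability tending to one. Aldous's criterion \cite{Ald78} gives tightness, and hence weak convergence to $\mathsf B$.

Next take $s=1$, and choose $y$ so that $2\Pr(|\mathsf B_1|\ge y)<1/e$. Apply the last display at the successive exits from balls of radius $2y\sigma_t$. For large $t$, this gives
\[
\qP_0^\omega(X_t^*>3yk\sigma_t)\le e^{-k}\qquad\text{for all integers }1\le k\le N^7 .
\]
Also, $X_t^*$ is at most a Poisson variable of mean $3t=3e^N$. By Cauchy--Schwarz, larger values of $X_t^*$ contribute $o(1)$ to any fixed moment. Hence, for every $q>0$ and all large $t$,
\begin{equation}\label{eq:moments}
\qE_0^\omega(X_t^*/\sigma_t)^q\le C_q\qquad\text{on }\mathcal G_t .
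\end{equation}
So all moments of $|X_t|/\sigma_t$ converge, uniformly on $\mathcal G_t$.

By \eqref{eq:good} and Lemma~\ref{lem:tail}, the event $\mathcal G_t^c$ contributes $o(1)$ to each annealed moment. This proves the annealed claims. For the quenched claims, let $t_n=e^{\sqrt n}$. By \eqref{eq:good} and the Borel--Cantelli lemma, almost every $\omega$ lies in $\mathcal G_{t_n}$ for all large $n$. So the invariance principle and \eqref{eq:moments} hold along $(t_n)$. They extend to all $t$ because $t_{n+1}/t_n\to1$, the limit process is continuous, and $X_t^*$ is monotone in $t$. The quenched moments converge by uniform integrability. \qed

\section{A lower bound in dimension two}\label{sec:2d}

Now let $d=2$. If the horizontal signs are given a bias, the mean velocity of the walk is known exactly. We compare this response with the number of horizontal lines that the walk has seen.

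\begin{proof}[Proof of Theorem~\ref{thm:2d}]
Write $X_t=(X_{1,t},X_{2,t})$, and let $\omega_y$ be the sign of the horizontal line at height $y$. Let $\mathcal R_t$ be the set of heights visited up to time $t$, and put $\Theta_t=\sum_{y\in\mathcal R_t}\omega_y$.

Condition on the jump times, the chosen axes and the vertical signs. Reveal each $\omega_y$ when the height $y$ is first reached. The revealed signs are independent and uniform, and $|\mathcal R_t|$ is a stopping time for this sequence. Wald's identity gives $\bE\Theta_t^2=\bE|\mathcal R_t|$.

Let $\bP_\beta$ be the annealed law when the horizontal signs have mean $\beta\in(-1,1)$. This environment is still translation invariant and doubly stochastic. So the environment seen from the walker is stationary, and $\bE_\beta X_{1,t}=\beta t$. Changing measure on the revealed signs gives
\[
\beta t=\bE\Big[X_{1,t}\prod_{y\in\mathcal R_t}(1+\beta\omega_y)\Big].
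\]
Both $|X_{1,t}|$ and $|\mathcal R_t|-1$ are at most the Poisson number of jumps, so we may differentiate at $\beta=0$. We obtain $\bE[X_{1,t}\Theta_t]=t$. With $M_t=\bE(X_t^*)^2$, Cauchy--Schwarz yields
\[
t^2\le\bE X_{1,t}^2\cdot\bE|\mathcal R_t|\le M_t\big(1+2\sqrt{M_t}\big).
\]
Hence $M_t\ge ct^{4/3}$ for $t\ge1$.

Suppose that $\|X_s\|_2=o(s^{2/3})$ as $s\to\infty$. Apply \eqref{eq:chain} with $q=2$ and $t2^{-m}\in[1,2)$. Since $\sum_l2^{l/2-2l/3}<\infty$, we get $\sqrt{M_t}=o(t^{2/3})+O(\sqrt t)$, a contradiction. So $\limsup_{t\to\infty}t^{-4/3}\bE|X_t|^2>0$. The claim about $D(\lambda)$ follows from \eqref{eq:tauber}.
\end{proof}

\end{document}
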